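\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bn}{\mathbf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\sn}{\mathsf n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Exponential stability for Klein--Gordon in finite regularity]{Exponential stability of typical solutions to nonlinear Klein--Gordon equations in finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small solutions of the nonlinear Klein--Gordon equation on the circle whose initial data have a fixed, finite Sobolev regularity. For every positive mass and for most Gaussian data of size $\eps$, we prove that each action, however high its frequency, is almost preserved for times $\exp(\eps^{-a})$, with $a>0$. For typical data, the usual requirement that the smoothness grow with the stability time is therefore unnecessary. The proof is a multiscale normal form whose only parameters are the actions. It rests on quasi-norms in which the resonant part of a Hamiltonian becomes small on average when the actions are located more precisely.
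\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the nonlinear Klein--Gordon equation on $\mathbb T=\mathbb R/2\pi\mathbb Z$,
\begin{equation}\tag{KG}\label{KG}
\partial_t^2\Phi=\partial_x^2\Phi-\mu\Phi-f(\Phi),
\end{equation}
where $\mu>0$, $\Phi(t,x)\in\mathbb R$, and $f(y)=\mathfrak c\,y^3+\mathcal O(y^5)$ is a real odd polynomial with $\mathfrak c\neq0$. We denote Fourier coefficients by a subscript and set
$$
\omega_n=\sqrt{n^2+\mu},\qquad z_n=\tfrac12\big(\Phi_n+i\omega_n^{-1}\partial_t\Phi_n\big).
$$
Then $\Phi_n=z_n+\overline{z_{-n}}$, and \eqref{KG} becomes
\begin{equation}\label{eq:z}
i\partial_tz_n=\omega_nz_n+\frac{f(\Phi)_n}{2\omega_n},\qquad n\in\mathbb Z.
\end{equation}
The linear equation preserves the \emph{actions} $I_n=|z_n|^2$. We ask how long they survive the nonlinearity when the solution has a small size $\eps$.

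Birkhoff normal forms give the classical answer \cite{Bou96,Bam03,BG06,BDGS07}. For almost every mass and every $r$, the super-actions (here $I_n+I_{-n}$) and the $H^s$ norm are almost preserved for times $\eps^{-r}$, provided that $s\geq s_0(r)$. The threshold $s_0(r)$ tends to infinity with $r$. For data of a given regularity, these theorems thus reach only a fixed power of $\eps^{-1}$.

Bernier, Gr\'ebert and Rivi\`ere \cite{BGR21} single out this restriction as the main weakness of the theory. They point to numerical experiments for \eqref{KG} on $\mathbb T$ (see \cite{CHL08}) which suggest that $s_0$ need not depend on $r$. On $\mathbb S^2$, and following \cite{BG21}, they remove it for the \emph{low} super-actions. Their estimate deteriorates with the frequency, so it controls neither the high modes nor the higher Sobolev norms.

We prove that the picture suggested by the numerics is correct for typical data. Let $(\zeta_n)_{n\in\mathbb Z}$ be independent standard complex Gaussian variables, and take
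\begin{equation}\label{eq:data}
z_n(0)=\rho_n\zeta_n,\qquad \rho_n=\eps\la n\ra^{-\sigma},\qquad \la n\ra=\sqrt{1+n^2}.
\end{equation}
Almost surely, $(\Phi(0),\partial_t\Phi(0))$ belongs to $H^s\times H^{s-1}$ exactly when $s<\sigma-\frac12$.

\begin{theorem}\label{thm:main}
There are absolute constants $\sigma_0,c>0$ with the following property. Let $\sigma\geq\sigma_0$, $\mu>0$ and $f$ be as above, and let $\eps$ be small enough depending on $(\sigma,\mu,f)$. With probability at least $1-\eps^c$, the solution to \eqref{KG} with data \eqref{eq:data} satisfies
$$
|t|\leq\exp\big(\eps^{-c/\sigma^2}\big)\quad\Rightarrow\quad\forall n\in\mathbb Z,\quad |I_n(t)-I_n(0)|\leq\eps^c\,I_n(0).
$$
\end{theorem}

The error on each action is small compared with that same action. We therefore obtain orbital stability in every Sobolev space containing the data. We state it for $u=(\mu-\partial_x^2)^{1/4}\Phi+i(\mu-\partial_x^2)^{-1/4}\partial_t\Phi$, whose coefficients are $u_n=2\sqrt{\omega_n}\,z_n$.

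\begin{corollary}\label{cor:main}
On the same event, for the same times and all $s<\sigma-1$, there are real phases $\vartheta_n(t)$ such that
$$
\Big\|u(t)-\sum_{n}e^{i\vartheta_n(t)}u_n(0)e^{inx}\Big\|_{H^s}\leq\eps^c\|u(0)\|_{H^s}.
$$
In particular $\|u(t)\|_{H^s}\leq(1+\eps^c)\|u(0)\|_{H^s}$.
\end{corollary}

\subsection*{Further bibliographical comments}
The use of random initial data in place of external parameters goes back to Bourgain \cite{Bou00}. It was developed for Schr\"odinger equations, through rational normal forms, in \cite{BFG20,BC24,LX23}. These works obtain polynomial times with a regularity depending on the exponent, or sub-exponential times in Gevrey classes. In fixed regularity, \cite{BG22} proves almost global existence for Schr\"odinger equations with specially chosen Fourier multipliers. For recent bounds on Sobolev norms for wave equations on tori, see \cite{FM26}.

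Stability for all times is known on infinite dimensional invariant tori of Schr\"odinger equations. We refer to \cite{Bou05,Con24,BCGP24} for equations with a convolution potential, and to \cite{BGR24,BP26} for equations without external parameters. For \eqref{KG}, finite dimensional tori were constructed in \cite{Pos96}. We know of no earlier result controlling all the actions of \eqref{KG}, for typical data of a fixed Sobolev regularity, beyond a fixed power of $\eps^{-1}$.

\subsection*{Comments about the results}
$\bullet$ No mass is excluded, and the stability time has the exponential form of Nekhoroshev's theorem.

\noindent$\bullet$ The result concerns the circle and typical data. We claim nothing about all data, about $\mathbb S^2$, or about infinite times.

\noindent$\bullet$ Our constant $\sigma_0$ is very large and we have not tried to lower it. What matters here is that it does not depend on the time scale.

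\subsection*{Comments about the proof}
As in Arnold's scheme \cite{Arn63}, we confine the actions to smaller and smaller boxes and perform one normal form step on each box. Modes are opened one group after another, as in \cite{Pos02,BGR24}. Three difficulties arise.

First, a Diophantine condition imposed on all monomials costs derivatives at each step. We impose no such condition. We remove the monomials whose divisor is large and keep the others. We measure coefficients in $\ell^\theta$ with $\theta=1/10$. A given monomial is kept with small conditional probability, so Markov's inequality makes the kept part very small. This is inspired by fractional moments \cite{AM93} and by the multiscale diagonalization of \cite{Imb16}.

Second, the dispersion is asymptotically linear. The accumulation of the frequencies on a lattice is the key to \cite{BG21,BGR21}, and we use it too. However, it produces infinite families of nearly equal divisors, which may fill the whole range allowed by a box. Such terms have to wait for a finer scale. The quasi-norm $\cN$ of Section \ref{sec:ham} measures how large they may be in the meantime.

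Third, the twist and the convexity of $n\mapsto\omega_n$ must persist for all modes. This requires bounds with essentially no loss in the four largest indices, together with a Lipschitz condition in the spirit of \cite{EK10}. Both are contained in a second quasi-norm $\|\cdot\|$.

\subsection*{Notations}
We fix $\eta=10^{-4}$, $\theta=1/10$, $p=20/31$, $c_0=10^{-5}\sigma^{-2}$ and
$$
T=\exp(\eps^{-c_0}),\quad K=\lfloor\eps^{-2c_0}\rfloor,\quad L=\lfloor T^{10^6}\rfloor,\quad a_n=\rho_n\max(K,\log\la n\ra).
$$
Thus $a_n=K\rho_n$ for $|n|\leq L$. A \emph{scale} is a number $b\in[T^{-2},\eps^\eta]$. We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $(\sigma,\mu,f)$. We write $X\preceq Y$ if $X\leq b^{-C/\sigma}Y$ with $C$ \emph{absolute}, for $\eps$ small enough. For instance $K^\sigma\preceq1$ and $\log L\preceq1$. Only finitely many such absolute constants occur, and we choose $\sigma_0$ so that all the factors $b^{-C/\sigma}$ are at most $b^{-\eta^3}$.

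\section{Hamiltonian formalism}\label{sec:ham}

\subsection{Functional setting}
Until Section \ref{sec:proofs} we keep only the modes $|n|\leq L$. The truncation of \eqref{eq:z} reads $\partial_tz_n=\{z_n,H\}$, where
$$
H=Z_2+\frac1{2\pi}\int_{\mathbb T}F(\Phi)\,dx,\qquad Z_2=\sum_n2\omega_n^2I_n,\qquad F(y)=\int_0^yf,
$$
$$
\{G,G'\}=\sum_n\frac1{2i\omega_n}\big(\partial_{z_n}G\,\partial_{\bar z_n}G'-\partial_{\bar z_n}G\,\partial_{z_n}G'\big).
$$
To a scale $b$ we attach
$$
R=b^{1.01},\qquad\gamma=b^{2+3\eta},\qquad M=b^{-10^4/\sigma}\preceq1,
$$
$$
r_n=2\max\big(a_n,b^{0.999}a_n^{0.001}\big),\qquad\gamma_n=\min(\gamma,r_n^2/4).
$$
A mode is \emph{open} if $r_n\geq R$, and \emph{closed} otherwise. The set of open modes is $\mathcal O$. If $|n|>M$ then $r_n\leq b^{10}$, so $n$ is closed. Open modes satisfy $\gamma_n\geq R^2/4$. Closed modes satisfy $a_n\leq b^{11}$ and $a_n\leq r_n\la n\ra^{-4}/100$.

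Set $y(n)=\max(0,\log(R/r_n))$ and $\alpha=500/\sigma$. Then $y$ is a $\frac1{2\alpha}$-Lipschitz function of $\log\la n\ra$, and
\begin{equation}\label{eq:y}
\la n\ra\preceq e^{2\alpha y(n)}\preceq\la n\ra .
\end{equation}

A \emph{box} is a product $C=\prod C_n$ of compact intervals $C_n\subset[0,a_n^2]$. For $1\leq\tau\leq4$ we set
$$
D_\tau=\{I\in\mathbb C^{\mathcal O}:\ \operatorname{dist}(I_n,C_n)<\tau\gamma_n\ \text{ for all }n\in\mathcal O\}.
$$
If $\tau\leq3$, then $|I_n|\leq r_n^2$ on $D_\tau$.

\begin{definition}
A \emph{Hamiltonian at scale $b$ on $C$} is a sum
$$
G=\sum_{k\in\mathbb Z^{\mathcal O}}\sum_{d\geq0}\sum_{\bn}G_{k,\bn}(I)\,e_k\,z^{\bn},\qquad e_k=\prod_{n\in\mathcal O}z_n^{\max(k_n,0)}\bar z_n^{\max(-k_n,0)} .
$$
Here $\bn=(\varsigma_i,n_i)_{i\leq d}$ is a tuple of signs and closed modes. The monomial $z^{\bn}$ is the product of the $z_{n_i}$ (if $\varsigma_i=1$) and the $\bar z_{n_i}$ (if $\varsigma_i=-1$). The coefficients are holomorphic on some $D_\tau$ and symmetric in $\bn$.

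The $|k|+d$ factors of $e_kz^{\bn}$, where $|k|=\sum|k_n|$, are its \emph{legs}, and their number is its \emph{degree}. Its \emph{net index} $\kappa$ is defined by letting $\kappa_n$ be the exponent of $z_n$ minus that of $\bar z_n$. We only allow monomials of even degree with zero momentum: $\sum n\kappa_n=0$. The degree is at most $K$, except for products and brackets, where it is at most $2K$.

The \emph{integrable part} $G^{\rm int}$ collects the monomials with $\kappa=0$.
\end{definition}

We order the closed legs so that $|n_1|\geq|n_2|\geq\cdots$. We set $N_i=\max(1,|n_i|)$ and $y_i=y(n_i)$, with the convention $N_i=1$ and $y_i=0$ for $i>d$. Since the momentum vanishes, every leg $n$ has a \emph{partner}, that is, another leg $n'$ with $|n|\leq2K|n'|$. In particular
\begin{equation}\label{eq:partner}
y_1\leq y_2+\iota,\qquad\text{where }\ \iota=\tfrac1{2\alpha}\log(2K)\ \text{ satisfies }\ e^\iota\preceq1.
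\end{equation}
We use three weights:
$$
w(\bn)=R^{\min(d,2)}\prod_{i\geq3}r_{n_i}=R^de^{-\sum_{i\geq3}y_i},\qquad V=we^{E_V},\qquad W=we^{E_W},
$$
$$
E_V=y_3+\min\big(y_3,0.9\log\tfrac1b\big),\qquad E_W=y_3+y_4-\min\big(\alpha(y_3-y_4),\log\tfrac1b\big).
$$
Both exponents are nondecreasing in $y_3$ and $y_4$ and are at least $(1-\alpha)y_3$. They increase by at most $2h$ when $y_3$ and $y_4$ increase by $h$. Integrable monomials have $y_3=y_4$, hence $V\leq W$.

We call $\bn$ \emph{separated} if $K^2\max(N_3,M)\leq N_1<L$. We then let $\bn^+$ be the tuple in which $|n_1|$ and $|n_2|$ are increased by one. This does not change the momentum. We put $\Delta G_{k,\bn}=G_{k,\bn^+}-G_{k,\bn}$. Finally, we write
$$
|G_{k,\bn}|_\tau=\prod_nr_n^{|k_n|}\,\sup_{D_\tau}|G_{k,\bn}|,
$$
and similarly for $\Delta G_{k,\bn}$.

\begin{definition}[Quasi-norms]
We set
\begin{equation}\label{eq:norm}
\|G\|_\tau^\theta=\sum_{k,d}\Big(\sup_{\bn}W|G_{k,\bn}|_\tau+R^2\sup_{\bn\ \rm separated}w\min(N_1^2,L)\,|\Delta G_{k,\bn}|_\tau\Big)^\theta .
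\end{equation}
A \emph{block} is a subset $\mathcal B$ of $\{1,\dots,L\}^2$ of one of the following types, where $X,Q\in\{1,2,4,\dots\}$. It comes with a mass $\pi_{\mathcal B}$ and a width $\delta_{\mathcal B}$:
$$
\begin{array}{llll}
{\rm(i)}&\{(x,q)\},&\pi_{\mathcal B}=1/(xq),&\delta_{\mathcal B}=0;\\
{\rm(ii)}&\{(x,q):x\geq X\}\ \text{for a fixed }q,&\pi_{\mathcal B}=1/q,&\delta_{\mathcal B}=q/X^2;\\
{\rm(iii)}&\{(x,q):q\geq Q\},&\pi_{\mathcal B}=1,&\delta_{\mathcal B}=1/Q.
\end{array}
$$
For a nonnegative array $A$ on $\{1,\dots,L\}^2$ we set
$$
\sn_\gamma(A)^p=\sum_{\mathcal B}\pi_{\mathcal B}\min(1,\gamma/\delta_{\mathcal B})\sup_{\mathcal B}A^p .
$$
Let $A_{k,d}(x,q)$ be the supremum of $V|G_{k,\bn}|_\tau$ over the $d$-tuples with $(N_1,N_3)=(x,q)$. We define
$$
\cN_\tau(G)^\theta=\sum_{k,d}\sn_\gamma(A_{k,d})^\theta .
$$
\end{definition}

Both $\|\cdot\|^\theta$ and $\cN^\theta$ are subadditive. Neither increases if we shrink the box or project onto the integrable or the non-integrable part. We omit $\tau$ when $\tau=1$.

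\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(a)] We have $\sn_\gamma(A)\preceq\sup A$. If $A'(x,q)$ is at most the supremum of $A$ over the points within distance $h\preceq1$ of $(x,q)$, then $\sn_\gamma(A')\preceq\sn_\gamma(A)$.
\item[(b)] If $q\leq2KM$, then $A(x,q)\leq b^{-1.034}\sn_\gamma(A)$. If $x,q\preceq1$, then $A(x,q)\preceq\sn_\gamma(A)$.
\item[(c)] If $d\leq3$, then $W|G_{k,\bn}|\leq b^{-1.034}\sn_\gamma(A_{k,d})$.
\item[(d)] If $N_4>M$, then $V\leq b^7W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum of all the masses is $\mathcal O(\log^2L)$. The $h$-neighborhood of a block is covered by $\mathcal O(h^2)$ blocks whose weights are comparable to its own up to a fixed power of $2h$, and each block is used polynomially many times in $h$. This gives (a).

Keeping one block of each type, we get $A(x,q)^p\leq4\Lambda\,\sn_\gamma(A)^p$, where
$$
\Lambda=\min\Big\{xq,\ \ q\max\Big(1,\frac q{\gamma x^2}\Big),\ \ \max\Big(1,\frac1{\gamma q}\Big)\Big\}.
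$$
The first two entries give $\Lambda\leq q^{4/3}\gamma^{-1/3}$, by a geometric mean with exponents $\frac23,\frac13$. Since $\gamma^{-1/(3p)}\leq b^{-1.0335}$, (b) follows. It implies (c) when $N_3\leq M$, because $W\leq V$ for $d\leq3$.

We now use the third entry too. The worst value of $q$ is $\gamma^{-2/7}$, and
$$
\Lambda^{1/p}\leq\gamma^{-5/(7p)}\leq b^{-2.215},\qquad q^{-1/2}\Lambda^{1/p}\leq\gamma^{-27/28}\leq b^{-1.929}.
$$
If $d=3$ and $q=N_3>M$, then $W\preceq b^{0.9}\max(q^{-1/2},b)\,V$ by \eqref{eq:y}. This completes (c). Finally, if $N_4>M$, then $V/W\leq b^{-1.9}r_{n_4}/R\leq b^7$.
\end{proof}

\subsection{Multilinear estimates}

\begin{lemma}\label{lem:weights}
Let $\bn',\bn''$ be the closed legs of two monomials. Let $\bn$ be obtained by deleting a leg of the same mode $\ell$ from each of them and concatenating. With obvious notation,
$$
R^2w\preceq w'w'',\qquad R^2V\preceq V'V'',\qquad R^2W\preceq\la\ell\ra W'W''.
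$$
If $\bn$ is the plain concatenation, the same bounds hold without $R^2$ and $\la\ell\ra$.
\end{lemma}

\begin{proof}
Let $y_\ell=y(\ell)$, or $y_\ell=0$ for a plain concatenation. The logarithm of $R^2w/(w'w'')$ (respectively $w/(w'w'')$) equals
\begin{equation}\label{eq:logw}
2y_\ell+(y_1+y_2)-(y_1'+y_2')-(y_1''+y_2'').
\end{equation}
The comparisons below hold up to $\mathcal O(\iota)$, by \eqref{eq:partner}.

Suppose first that $\ell$ is one of the first two legs of a factor, say $\bn''$. The list $(y_i)$ is then the union of $(y_i')_{i\geq1}$ and $(y_i'')_{i\geq3}$, and $y_3''\leq y_\ell\leq y_1'$. Hence \eqref{eq:logw} is nonpositive, and $y_3,y_4$ are the two largest of $y_3',y_4',y_3'',y_4''$. So $E_V\leq\max(E_V',E_V'')$. If $y_3,y_4$ come from the same factor, then also $E_W\leq\max(E_W',E_W'')$. Otherwise $y_4'<y_3''\leq y_\ell$, which forces $y_3'\leq y_\ell$, and
$$
E_W\leq y_3'+y_3''\leq E_W'+E_W''+2\alpha y_\ell .
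$$

Suppose next that $y_\ell\leq\min(y_3',y_3'')$. We may assume $y_1''\leq y_1'$, and we set $h=y_1''-y_\ell$. Then \eqref{eq:logw} is at most $-2h$. Moreover $y_3\leq\max(y_3',y_1'')\leq y_3'+h$, so $E_V\leq E_V'+2h$. If $y_\ell\leq y_4'$, then likewise $y_4\leq y_4'+h$ and $E_W\leq E_W'+2h$. Otherwise $y_\ell=y_3'$ and $y_3,y_4\leq y_1''$, so
$$
E_W\leq2h+2y_\ell\leq2h+E_W'+E_W''+2\alpha y_\ell .
$$
We conclude with \eqref{eq:y}.
\end{proof}

\begin{proposition}\label{prop:bracket}
Let $1\leq\tau'\leq\tau-1/K$ and $\tau\leq3$. Then
\begin{align}
\|\{G,G'\}\|_{\tau'}&\preceq R^{-2}\|G\|_\tau\|G'\|_\tau,\label{eq:br1}\\
\cN_{\tau'}(\{G,G'\})&\preceq R^{-2}\big(b^{-1.034}\cN_\tau(G)\cN_\tau(G')+b^7\|G\|_\tau\|G'\|_\tau\big).\label{eq:br2}
\end{align}
If $G$ is integrable, the factor $b^{-1.034}\cN_\tau(G)$ may be replaced by $\|G\|_\tau$. The same estimates hold for the product $GG'$, without $R^{-2}$.
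\end{proposition}

\begin{proof}
By subadditivity, we may assume that each Hamiltonian has only one pair $(k,d)$. Recall that $e_ke_{k'}=I^\beta e_{k+k'}$ for some $\beta$, and that $|I_n|\leq r_n^2$.

The open modes contribute $\mathcal O(K)$ terms to the bracket. Up to factors $\mathcal O(K^2)$, each one is a product in which a coefficient is differentiated with respect to $I_n$, or in which $e_ke_{k'}$ is divided by a factor $I_n$ that it contains. The cost is $K/\gamma_n\preceq R^{-2}$ by Cauchy's estimate, or $r_n^{-2}\leq R^{-2}$. The closed legs are concatenated.

A closed mode $\ell$ contributes a contraction as in Lemma \ref{lem:weights}, with a factor $1/\omega_\ell$. After symmetrization, the coefficient of $\bn$ is an average over the ways of distributing its legs between the two factors. For each of them, the momentum leaves at most two choices for the contracted leg. Lemma \ref{lem:weights} therefore bounds the first supremum in \eqref{eq:norm}.

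\medskip
\noindent\underline{$\star$ \emph{The differences.}} By \eqref{eq:y} we have $wN_3^2\preceq W$. So the bound
\begin{equation}\label{eq:lip}
w\min(N_1^2,L)\,|\Delta G_{k,\bn}|\preceq R^{-2}\|G\|
\end{equation}
also holds for non-separated tuples whose first two legs can be shifted.

Let $\bn$ be a separated tuple of the bracket. If its first two legs come from the same factor, $\Delta$ acts on that factor only, and we use \eqref{eq:lip}. Otherwise, the momentum forces a contraction on a mode $\ell$ with $|\ell|$ comparable to $N_1$. This leg is one of the first two legs of both factors, and it is shifted along with them. Then $\Delta$ falls on one of the two coefficients, or on $1/\omega_\ell$, where it gives $\mathcal O(N_1^{-2})$. If the shifted mode leaves $[-L,L]$, the unmatched term carries $1/\omega_\ell\lesssim1/L$. In each case, the bound on $w$ in Lemma \ref{lem:weights} gives \eqref{eq:br1}.

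\medskip
\noindent\underline{$\star$ \emph{The estimate of $\cN$.}} The tuples with $N_4>M$ are handled by \eqref{eq:br1} and Lemma \ref{lem:blocks}(a),(d). Assume then that $N_4\leq M$. Let $h=2KM$, and call a factor \emph{light} if its third leg is at most $h$.

At least one factor is light, since otherwise four legs larger than $M$ would remain. An integrable factor is always light. Indeed, it would otherwise have four legs larger than $h$, and a contracted one would be replaced by its partner in the other factor. Say that $\bn'$, which belongs to $G$, is light. Then $V'|G_{k',\bn'}|$ is at most $b^{-1.034}\cN(G)$, and at most $\|G\|$ if $G$ is integrable.

If $N_1''\leq4K^2h$, then $V''|G'_{k'',\bn''}|\preceq\cN(G')$, and we conclude with Lemma \ref{lem:weights} and Lemma \ref{lem:blocks}(a).

Otherwise $N_2''>2Kh$. If $N_1'\leq2Kh$, then $\bn$ and $\bn''$ have the same legs above $2Kh$. If $N_1'>2Kh$, then $N_2'>h$, and one of the first two legs of $\bn'$ must be contracted, since $N_4\leq M$. In that case $\bn$ is obtained from $\bn''$ by changing the modulus of one leg by at most $Kh$ and adding legs not larger than $h$. In both cases $(N_1,N_3)$ is within $\mathcal O(Kh)$ of $(N_1'',N_3'')$. Lemma \ref{lem:weights} and Lemma \ref{lem:blocks}(a) give \eqref{eq:br2}.

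Products are treated in the same way.
\end{proof}

\subsection{Change of scale}
Objects attached to the next scale $b_\sharp=b^{1+\eta}$ carry a symbol $\sharp$. A mode is \emph{active} if $a_n>b_\sharp$. Active modes are open at both scales. For the other modes, $r_n^\sharp=b^{0.999\eta}r_n$. For $k\in\mathbb Z^{\mathcal O^\sharp}$, we denote by $k^{\rm ac}$ and $k^{\rm in}$ its restrictions to the active and the inactive modes.

A Hamiltonian at scale $b$ is also one at scale $b_\sharp$, once the legs that open have been absorbed in $e_k$ and in the coefficients. This preserves the net index and does not raise the degree.

\begin{lemma}\label{lem:scale}
Let $G$ be a Hamiltonian at scale $b$ on $C$. At scale $b_\sharp$, on the same box and with $\tau=3$, the following hold.
\begin{enumerate}
\item[(a)] $\|G\|_3^\sharp\preceq\|G\|$.
\item[(b)] If we drop the first supremum in \eqref{eq:norm} for $d\leq3$, the remaining quantity is $\preceq b^{4.04\eta}\|G\|$.
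\item[(c)] $\sum_{k,d}\big(b^{-\eta e(k,d)}\sn_\gamma(A^\sharp_{k,d})\big)^\theta\preceq\cN(G)^\theta$. Here $e(k,d)=5.088$ if $|k^{\rm in}|+d\geq6$. Otherwise $e(k,d)=2.02$ if $d\geq2$, and $e(k,d)=0$ if $d\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\in\mathcal O$ we have $3\gamma_n^\sharp\leq\gamma_n$, so the new domain is admissible. The legs that open are the last ones of a tuple, and they are at most $M_\sharp$. There are at most $(4M_\sharp+2)^i$ ways to choose $i$ of them, and the symmetry gives a factor at most $K^i$. The weight of each decreases at least by $b^{0.999\eta}$. We spend $b^{0.001\eta}$ on each, and note that
$$
\sum_i\big((4M_\sharp+2)K^\theta b^{0.001\eta\theta}\big)^i\leq2 .
$$
After this, every inactive open leg and every closed leg still gains $b^{0.998\eta}$, and every factor $R$ gains $b^{1.01\eta}$.

The last term of $E_W$ decreases by at most $\mathcal O(\alpha\log\frac1b)$, which is harmless. This proves (a). For (b), note that $W$ contains $R^4$ when $d\geq4$, and so does $R^2w$ when $d\geq2$. Moreover, a tuple which is separated at scale $b_\sharp$ comes from tuples separated at scale $b$.

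The last term of $E_V$ vanishes if $d\leq2$, and increases by at most $0.9\eta\log\frac1b$ otherwise. Also, $(N_1,N_3)$ moves by at most $M_\sharp$. Since $6\cdot0.998-0.9=5.088$ and $3.03-0.9>2.02$, (c) follows from Lemma \ref{lem:blocks}(a).
\end{proof}

\subsection{Derivatives}
We regard $z$ and $\bar z$ as independent complex variables, and set
$$
\mathcal U=\big\{|z_n|,|\bar z_n|\leq a_n\ \text{ for all }n,\quad\operatorname{dist}(z_n\bar z_n,C_n)\leq\gamma_n/2\ \text{ for }n\in\mathcal O\big\}.
$$

\begin{lemma}\label{lem:field}
On $\mathcal U$ we have
$$
|\{z_n,G\}|+|\{\bar z_n,G\}|\preceq R^{-2}\|G\|\,\frac{a_n}{\la n\ra},\qquad\text{and}\qquad|\{I_n,G\}|\preceq\|G\|\ \text{ if }n\in\mathcal O.
$$
Moreover $|G|\leq\|G\|$, and the part of $G$ of degree larger than $K$ is bounded by $2^{-K}\|G\|$.
\end{lemma}

\begin{proof}
We have $W\geq w\geq\prod r_{n_i}$. Furthermore $a_n/r_n\leq\frac12$ for open modes, and $\sum2a_n/r_n\leq\frac12$ over the closed ones. This gives all the claims but the first.

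For the first, a derivative falling on a coefficient costs $a_n/\gamma_n$. If it removes a leg $n$, consider a partner $n'$ of this leg; it satisfies $a_{n'}\preceq a_n$. The weight of the monomial is at least $R^2$ times the product of the $r$'s of all legs other than these two. We sum over the other closed legs. They determine $n'$, up to two choices, when $n'$ is closed. The bracket supplies the factor $1/\omega_n$.
\end{proof}

An integrable Hamiltonian is a function of all the actions. We consider it on the convex set
$$
\mathcal D=\big\{\operatorname{dist}(I_n,C_n)<\gamma_n/2\ \text{ for }n\in\mathcal O,\quad|I_n|^{1/2}<r_n\la n\ra^{-4}/50\ \text{ for }n\notin\mathcal O\big\}.
$$
This set contains $C$. It also contains $\mathcal D^\sharp$ and $D_4^\sharp\times\{0\}$ for every sub-box of $C$. We write $\partial_n=\partial_{I_n}$.

\begin{lemma}\label{lem:int}
If $Y$ is integrable, then on $\mathcal D$
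$$
|\partial_nY|+|\partial_n\partial_{n'}Y|+\min(\la n\ra^2,L)\,|\partial_{n+1}Y-\partial_nY|\preceq R^{-4}\|Y\| .
$$
\end{lemma}

\begin{proof}
For an integrable monomial, $W$ gives the weight $R$ to the first four closed legs. A derivative in a closed action removes two legs, and a derivative in an open action costs $\mathcal O(R^{-2})$. Summing over the remaining legs, we obtain $|\partial_nY|\preceq R^{-2}\|Y\|$ and $|\partial_n\partial_{n'}Y|\preceq R^{-4}\|Y\|$. This also settles the last term when $|n|\leq K^3M$.

For larger $n$, consider first the monomials in which all the other closed modes are at most $|n|/(2K^2)$. They are controlled by the second supremum in \eqref{eq:norm}. The other monomials still contain, after differentiation, an action $I_{n'}$ with $|n'|>|n|/(2K^2)$. By the definition of $\mathcal D$, they gain a factor $\preceq\la n\ra^{-2}$.
\end{proof}

\section{Good actions}\label{sec:good}

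An integrable Hamiltonian $Z$, real for real actions, is \emph{admissible} if the functions $m_n=\partial_nZ$ satisfy, on $\mathcal D$ and for all $n,n'$,
\begin{equation}\label{eq:adm}
|m_n|+\min(\la n\ra^2,L)|m_{n+1}-m_n|+|\partial_{n'}m_n-3\mathfrak c(2-\mathbf 1_{n=n'})|\leq\eps^{\eta/100}.
\end{equation}
In this section $Z$ is admissible. The frequencies of $Z_2+Z$ are $\lambda_n=\omega_n+m_n/(2\omega_n)$. The quantities $\nu_n=\lambda_n-|n|$ satisfy
\begin{equation}\label{eq:nu}
|\nu_n|\lesssim\la n\ra^{-1},\qquad|\nu_{n+1}-\nu_n|\lesssim\la n\ra^{-2}.
\end{equation}
The next lemma is a perturbed version of a classical bound, see \cite{Pos96}.

\begin{lemma}\label{lem:four}
Let $\kappa\neq0$ have zero momentum and $|\kappa|\in\{2,4\}$. If $|\kappa|=4$, assume that its support meets $[-M_\sharp,M_\sharp]$. Then $|\kappa\cdot\lambda|\gtrsim M_\sharp^{-3}$ on $C$.
\end{lemma}

\begin{proof}
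The claim is clear if all the signs agree, which is always the case when $|\kappa|=2$.

Consider $\lambda_{n_1}+\lambda_{n_2}+\lambda_{n_3}-\lambda_{n_4}$ with $n_4=n_1+n_2+n_3$, and let $n$ be the index of smallest modulus. If $n=n_4$, we use $\omega_{n_1}+\omega_{n_2}+\omega_{n_3}\geq(n_4^2+9\mu)^{1/2}$. If, say, $n=n_1$, we use $\omega_{n_4}\leq\omega_{n_2}+\omega_{n_3}+|n_1|$. In both cases the unperturbed divisor is $\gtrsim\la n\ra^{-1}$, while the perturbation is $\mathcal O(\eps^{\eta/100}\la n\ra^{-1})$.

It remains to treat $\lambda_{n_1}+\lambda_{n_2}-\lambda_{n_3}-\lambda_{n_4}$ with $n_1+n_2=n_3+n_4$ and $n_1<n_3\leq n_4<n_2$. Replace $m_n$ by a constant on each of the half-lines $\pm n\geq\sqrt L$, namely by its value at the end point. This changes the divisor by $\mathcal O(L^{-1/2})$, which is negligible. By \eqref{eq:adm}, the modified frequencies satisfy
$$
\lambda_{n+1}-2\lambda_n+\lambda_{n-1}\gtrsim\la n\ra^{-3}.
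$$
The divisor is a sum of such second differences in which every $n\in(n_1,n_2)$ occurs. One of these $n$ satisfies $|n|\leq M_\sharp+1$.
\end{proof}

A box is \emph{regular} at scale $b$ if $C_n=[0,a_n^2]$ when $a_n^2\leq\gamma$, and $|C_n|\in[\gamma/2,\gamma]$ otherwise. From now on $C$ is regular. Let $\xi=(\rho_n^2|\zeta_n|^2)_{|n|\leq L}$, and let $\mathbb P_C$ be the law of $\xi$ conditioned on $\xi\in C$. It is a product measure.

\begin{lemma}\label{lem:anti}
If $|\kappa|\leq K$ and $\kappa$ does not vanish on the active modes, then for all $\delta>0$
$$
\mathbb P_C\big(\operatorname{dist}(\kappa\cdot\lambda(\xi),\mathbb Z)\leq\delta\big)\preceq\delta/\gamma .
$$
\end{lemma}

\begin{proof}
Let $n_0$ maximize $|\kappa_n|/\omega_n$ among the active modes. These are the lowest modes, so $\sum|\kappa_n|/\omega_n\leq K|\kappa_{n_0}|/\omega_{n_0}$. Choose $|n_1|\leq K$ with $\kappa_{n_1}=0$. By \eqref{eq:adm},
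$$
(\partial_{n_0}-\partial_{n_1})\,\kappa\cdot\lambda=-\frac{\kappa_{n_0}}{2\omega_{n_0}}\big(3\mathfrak c+\mathcal O(K\eps^{\eta/100})\big),
$$
and the modulus of this quantity is $\gtrsim1/M$.

For $n\in\{n_0,n_1\}$ we have $\rho_n^2\gtrsim K^{-2\sigma-2}b_\sharp^2$, hence $\rho_n^2\geq\gamma$. So $|C_n|\geq\gamma/2$, and the density of $\xi_n$ varies by at most a factor $e$ on $C_n$. Finally, $\kappa\cdot\lambda$ oscillates by less than $1$ on $C$, so only boundedly many integers matter. We conclude by Fubini's theorem along the direction of differentiation.
\end{proof}

We cut $C$ into boxes $C'$ which are regular at scale $b_\sharp$, and we set $\hat\gamma=b^{2\eta}\gamma$. Note that $\gamma_\sharp=b^{3\eta^2}\hat\gamma$. Let $\xi^*$ be the corner of $C'$ closest to the origin. By \eqref{eq:adm}, if $|\kappa|\leq K$,
\begin{equation}\label{eq:osc}
|\kappa\cdot\lambda(I)-\kappa\cdot\lambda(\xi^*)|\leq\hat\gamma/2\qquad\text{for }I\in C'\cup(D_3^\sharp\times\{0\}),
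\end{equation}
since the left-hand side is $\preceq\gamma_\sharp$. We define the cutoff
$$
\psi_\kappa=\min\Big(1,\max\Big(0,\frac{|\kappa\cdot\lambda(\xi^*)|}{\hat\gamma}-1\Big)\Big).
$$
We denote by $\psi P$ the Hamiltonian obtained from $P$ by multiplying each monomial by $\psi_\kappa$.

\begin{proposition}\label{prop:good}
Assume that $P^{\rm int}=0$, $\|P\|\leq b^{4.039}$ and $\cN(P)\leq b^{5.08}$. Call the box $C'$ \emph{good} if, at scale $b_\sharp$ on $C'$,
$$
\cN^\sharp_3(P-\psi P)\leq b^{5.08+5.085\eta}.
$$
Then the union of the good boxes has $\mathbb P_C$-probability at least $1-b^{\eta/1000}$.
\end{proposition}

\begin{proof}
Let $A^\sharp_{k,d}$ be the arrays of Lemma \ref{lem:scale}. They do not depend on $C'$. Say that a monomial \emph{survives} if $\psi_\kappa\neq1$. By \eqref{eq:osc}, this implies $|\kappa\cdot\lambda(\xi)|\leq3\hat\gamma$ for all $\xi\in C'$.

Three families of monomials require no probability.
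\begin{itemize}
\item Those with $N_4>M_\sharp$ contribute at most $b^{10}$, by Lemma \ref{lem:blocks}(a),(d).
\item Those with $|k^{\rm in}|+d\geq6$ contribute $\preceq b^{5.08+5.088\eta}$, by Lemma \ref{lem:scale}(c) and $\sn_{\gamma_\sharp}\leq\sn_\gamma$.
\item Among the others, those with $k^{\rm ac}=0$ have degree at most $4$, by parity. By Lemma \ref{lem:four}, they do not survive.
\end{itemize}

Fix now $(k,d)$ with $k^{\rm ac}\neq0$ and $d\leq5$. Let $\tilde A_{k,d}\leq A^\sharp_{k,d}$ be the random array formed with the surviving monomials such that $N_4\leq M_\sharp$.

If $d\leq1$, the momentum leaves at most two tuples. By Lemma \ref{lem:anti},
\begin{equation}\label{eq:E1}
\mathbb E\,\sn_{\gamma_\sharp}(\tilde A_{k,d})^\theta\preceq b^{2\eta}\,\sn_\gamma(A^\sharp_{k,d})^\theta .
\end{equation}

If $d\geq2$, we claim that for every block
\begin{equation}\label{eq:surv}
\mathbb P_C\big(\tilde A_{k,d}\not\equiv0\text{ on }\mathcal B\big)\preceq\min\big(1,\max(\hat\gamma,\delta_{\mathcal B})/\gamma\big).
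\end{equation}
A block of type (i) contains $\preceq1$ tuples, because the second leg is determined by the others. So Lemma \ref{lem:anti} applies directly.

For type (ii), we show that the first two legs of a surviving tuple contribute to $\kappa\cdot\lambda$ an integer plus an error $\preceq q/X^2$. If these legs have opposite signs $\varsigma_i$ and $n_1n_2>0$, then $|n_1-n_2|\preceq q$, and we use the second bound in \eqref{eq:nu}. In the other cases, either the momentum or the inequality $|\kappa\cdot\lambda|\leq1$ forces $N_1\preceq q$, and we use the first bound. We now apply Lemma \ref{lem:anti} to the net index of the remaining legs, for which there are $\preceq1$ possibilities.

For type (iii), there is nothing to prove unless $Q>1/\gamma$. In that case the first three legs contribute an integer plus $\mathcal O(1/Q)$, and we argue in the same way. This proves \eqref{eq:surv}.

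For all $\delta\geq0$ we have
$$
\min(1,\gamma_\sharp/\delta)\,\min\big(1,\max(\hat\gamma,\delta)/\gamma\big)\leq b^{2\eta}\min(1,\gamma/\delta).
$$
Hence $\mathbb E\,\sn_{\gamma_\sharp}(\tilde A_{k,d})^p\preceq b^{2\eta}\sn_\gamma(A^\sharp_{k,d})^p$. Since $2/p=3.1$, Jensen's inequality gives
\begin{equation}\label{eq:E2}
\mathbb E\,\sn_{\gamma_\sharp}(\tilde A_{k,d})^\theta\preceq b^{3.1\eta\theta}\,\sn_\gamma(A^\sharp_{k,d})^\theta .
\end{equation}
By \eqref{eq:E1}, \eqref{eq:E2} and Lemma \ref{lem:scale}(c), the sum of these expectations over $(k,d)$ is $\preceq b^{(5.08+5.12\eta)\theta}$. By Markov's inequality, the corresponding random sum is at most $b^{(5.08+5.1\eta)\theta}$ outside an event of probability $b^{\eta/1000}$.
\end{proof}

\section{Normal form}\label{sec:NF}

Let $Z^{\geq}$ denote the part of $Z$ with at least four closed legs. We say that a real Hamiltonian $Z_2+Z+P$ is \emph{prepared} at scale $b$ on $C$ if $Z$ is integrable, $P^{\rm int}=0$ and
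\begin{equation}\label{eq:prep}
\|P\|\leq b^{4.039},\qquad\|Z^{\geq}\|\leq b^{4.039},\qquad\cN(P)\leq b^{5.08}.
\end{equation}
We also use the norm $|z|_a=\sup_n|z_n|/a_n$.

\begin{theorem}\label{thm:NF}
Let $G=Z_2+Z+P$ be prepared at scale $b$ on a regular box $C$, with $Z$ admissible, and let $C'\subset C$ be good. There exist a Hamiltonian $G_\sharp=Z_2+Z_\sharp+P_\sharp$, prepared at scale $b_\sharp$ on $C'$, and a Hamiltonian flow $\phi^t$ with the following properties.
\begin{enumerate}
\item[(a)] On $\mathcal D^\sharp$, the left-hand side of \eqref{eq:adm} for $Z_\sharp$ exceeds that for $Z$ by at most $b^{0.014}$.
\item[(b)] Let $v$ satisfy $I(v)\in C'$ and $|v|_a\leq\frac34$. Then $\phi^t$ is defined near $v$ for $|t|\leq1$, and
$$
|\phi^t(v)_n-v_n|\leq b^{0.017}\frac{a_n}{\la n\ra},\qquad|I_n(\phi^t(v))-I_n(v)|\leq b^{2.03}\ \text{ for }n\in\mathcal O^\sharp .
$$
\item[(c)] Near such a point, $G\circ\phi^1=G_\sharp+\mathcal R$. In the norm $|\cdot|_a$, we have $\|d\phi^t(v)\|\leq b^{-3}$ and $\|d\mathcal R(v)\|\leq2^{1-K}b^{-3}$.
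\end{enumerate}
\end{theorem}

\begin{proof}
We work at scale $b_\sharp$ on $C'$, starting from $\tau=3$, and we omit $\sharp$ on the quasi-norms. By Lemma \ref{lem:scale}, the bounds \eqref{eq:prep} still hold with $\preceq$. We have $R_\sharp^2=b^{2.020202}$ and $\hat\gamma=b^{2.0005}$.

\medskip
\noindent\underline{$\star$ \emph{The cohomological equation.}} Let $\Omega=\kappa\cdot\lambda(I,0)$, where the closed actions are set to zero. Define the real Hamiltonian $\chi$ by
$$
\chi_{k,\bn}=i\psi_\kappa P_{k,\bn}/\Omega .
$$
By \eqref{eq:osc}, $|\Omega|\geq\hat\gamma/2$ whenever $\psi_\kappa\neq0$.

Let $\bn$ be separated. If its first two legs have opposite signs, then $|\Delta\Omega|\lesssim N_1^{-2}$ by \eqref{eq:nu}. If they have the same sign, then $|\Omega|\geq N_1$, $|\Delta\Omega|\lesssim1$, and the cutoff equals $1$. In both cases
\begin{equation}\label{eq:dpsi}
|\Delta\psi_\kappa|\lesssim\hat\gamma^{-1}N_1^{-2},\qquad|\Delta(\psi_\kappa/\Omega)|\lesssim\hat\gamma^{-2}N_1^{-2}.
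\end{equation}
Since $R_\sharp^2\leq\hat\gamma$, we obtain
\begin{equation}\label{eq:chi}
\|\psi P\|_3\preceq b^{4.039},\qquad\|\chi\|_3\preceq b^{2.0385},\qquad\cN_3(\chi)\preceq b^{3.0795}.
\end{equation}

Now $Z-Z^{\geq}$ is affine in the closed actions, so
$$
\{Z_2+Z-Z^{\geq},\chi\}=-\psi P+E,\qquad E=\sum_{\ell\in\mathcal O^\sharp}\Theta_\ell\,\{I_\ell,\chi\},
$$
where $\Theta_\ell=\sum_{n\notin\mathcal O^\sharp}\partial_\ell m_n(I,0)\,I_n$. The coefficients of $\Theta_\ell$ are bounded, by \eqref{eq:adm}. By Cauchy's estimate, their differences are $\lesssim R_\sharp^{-2}/\min(\la n\ra^2,L)$. Hence $\|\Theta_\ell\|_3\lesssim R_\sharp^2$.

\medskip
\noindent\underline{$\star$ \emph{The new Hamiltonian.}} Let $\Pi$ be the projection on the monomials of degree at most $K$, and let $\mathcal L=\Pi\{\cdot,\chi\}$. Put $\tn{Y}=\max(\|Y\|,b^{-1.041}\cN(Y))$, so that $\tn{P},\tn{\psi P}\preceq b^{4.039}$. By Proposition \ref{prop:bracket} and \eqref{eq:chi}, at the price of decreasing $\tau$ by $1/K$,
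$$
\tn{\{Y,\chi\}}\leq b^{0.017}\tn{Y},\qquad\tn{\{Z^{\geq},\chi\}}\leq b^{4.056},\qquad\tn{E}\leq b^{4.056}.
$$
The last two bounds use the version of \eqref{eq:br2} for an integrable factor. Define
$$
G_t=\sum_{i=0}^K\frac{t^i}{i!}\mathcal L^iG .
$$
Then $G_1=Z_2+Z+(P-\psi P)+S$, where
$$
S=\Pi E+\sum_{i=1}^K\frac{\mathcal L^i(P+Z^{\geq})}{i!}+\sum_{i=2}^K\frac{\mathcal L^{i-1}(\Pi E-\psi P)}{i!}.
$$
So $\tn{S}\leq b^{4.055}$ at $\tau=1$. We set
$$
Z_\sharp=Z+S^{\rm int},\qquad P_\sharp=P-\psi P+S-S^{\rm int},\qquad G_\sharp=G_1 .
$$
Property (a) follows from Lemma \ref{lem:int}, since $R_\sharp^{-4}b^{4.055}\leq b^{0.0145}$.

Let us check \eqref{eq:prep} at scale $b_\sharp$. The box $C'$ is good and $\cN(S)\leq b^{5.096}$, so $\cN(P_\sharp)\leq b_\sharp^{5.08}$. By Lemma \ref{lem:blocks}(c), the first supremum in \eqref{eq:norm} for $d\leq3$ therefore contributes at most $b_\sharp^{4.046}$ to $\|P_\sharp\|$. By Lemma \ref{lem:scale}(b) and \eqref{eq:dpsi}, the rest of $\|P_\sharp\|$ is
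$$
\preceq b^{4.039+4.04\eta}+R_\sharp^2\hat\gamma^{-1}b^{4.039}+b^{4.055}.
$$
Hence $\|P_\sharp\|\leq b_\sharp^{4.039}$. The bound on $Z_\sharp^{\geq}$ follows from Lemma \ref{lem:scale}(b) in the same way.

\medskip
\noindent\underline{$\star$ \emph{The new variables.}} Let $\phi^t$ be the flow of $\chi$. By Lemma \ref{lem:field} and \eqref{eq:chi}, the bounds in (b) hold as long as the complexified trajectory stays in $\mathcal U^\sharp$. They imply that an open action moves by at most $\min(b^{2.03},3b^{0.017}a_n^2)\leq\gamma_n^\sharp/10$. Therefore every trajectory starting in the complex ball of center $v$ and radius $b^3$, for $|\cdot|_a$, stays in $\mathcal U^\sharp$ for $|t|\leq1$. This gives (b), and the bound on $d\phi^t$ follows from Cauchy's estimate.

Differentiating $G_t\circ\phi^{1-t}$, we find
$$
\mathcal R=G\circ\phi^1-G_1=\int_0^1\Big((\mathrm{Id}-\Pi)\{G_t,\chi\}+\frac{t^K}{K!}\mathcal L^{K+1}G\Big)\circ\phi^{1-t}\,dt .
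$$
We have $\|\{G_t,\chi\}\|\leq1$ and $\|\mathcal L^{K+1}G\|\leq2^{-K}$. By Lemma \ref{lem:field}, $|\mathcal R|\leq2^{1-K}$ on the complex ball. Cauchy's estimate completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
Let $b_0=\eps^\eta$ and $b_{j+1}=b_j^{1+\eta}$. Let $J$ be the first index such that $b_J\leq1/T$; then $b_J\geq T^{-2}$. In this section $\gamma^{(j)}$ denotes the value of $\gamma$ at scale $b_j$.

\medskip
\noindent\underline{\emph{$\triangleright$ Initialization.}} At scale $b_0$ we have $r_n\leq b_0^9$ for all $n$. So all the modes are closed, and the box $\prod[0,a_n^2]$ is regular. Write $H=Z_2+Z+P$, where $Z$ is the integrable part of the potential energy.

In each degree, the coefficients of the potential energy are constant on the tuples of zero momentum. Their differences therefore vanish, and $\|P\|,\|Z^{\geq}\|\lesssim R^4$. Moreover $\cN(P)\leq b_0^{10}$. Thus $H$ is prepared. We have
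$$
Z=\frac{3\mathfrak c}2\Big(2\Big(\sum_nI_n\Big)^2-\sum_nI_n^2\Big)+Y,\qquad\|Y\|\lesssim R^4b_0^{18}.
$$
By Lemma \ref{lem:int}, the left-hand side of \eqref{eq:adm} is at most $b_0$.

\medskip
\noindent\underline{\emph{$\triangleright$ The iteration.}} We cut the boxes successively as in Section \ref{sec:good}, keep the good ones, and apply Theorem \ref{thm:NF} on each of them. Admissibility persists, because $b_0+\sum_jb_j^{0.014}\leq\eps^{\eta/100}$. Put
$$
\beta_{j,n}=b_j^{0.01}\min(a_n^2,\gamma^{(j)}).
$$
Let $\mathcal G$ be the set of $\xi\in\prod[0,a_n^2/4]$ with the following two properties, for all $j\leq J$:
\begin{itemize}
\item $\xi$ lies in a box kept at level $j$;
\item each $\xi_n$ is at distance at least $3\beta_{j,n}$ from the interior cut points of level $j$.
\end{itemize}

Let us estimate the probability of $\mathcal G$. We have $\mathbb P(\exists n\in\mathbb Z:|z_n(0)|>a_n/2)\leq e^{-K}$. At level $j$, only $\preceq1$ modes are cut. Each has at most $2a_n^2/\gamma^{(j)}$ cut points, and $\xi_n$ has density at most $\rho_n^{-2}$. So the margins at level $j$ cost a probability $\preceq b_j^{0.01}$. With Proposition \ref{prop:good}, we get
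\begin{equation}\label{eq:G}
\mathbb P(\xi\in\mathcal G)\geq1-2b_0^{\eta/1000}.
\end{equation}

Define the open sets
$$
U_j=\big\{v:\ \exists\,\xi\in\mathcal G,\ \forall n,\ |I_n(v)-\xi_n|<\beta_{j,n}\big\}\subset\{|v|_a\leq\tfrac34\}.
$$
Let $\phi_j$ be the map on $U_{j+1}$ given, on each box of level $j+1$, by the time one flow of Theorem \ref{thm:NF}. By (b), it moves $I_n$ by at most $\beta_{j+1,n}$. It therefore keeps each point inside its box, and so it is injective. Since $2\beta_{j+1,n}\leq\beta_{j,n}$, it maps $U_{j+1}$ into $U_j$.

Thus $\Psi=\phi_0\circ\cdots\circ\phi_{J-1}$ is a symplectic diffeomorphism from $U_J$ onto an open subset of $U_0$. We have $\prod_{j<J}b_j^{-3}\leq b_J^{-3/\eta}\leq T^{6\cdot10^4}$. Theorem \ref{thm:NF} and the chain rule then give
\begin{equation}\label{eq:Psi}
|\Psi(v)_n-v_n|\leq2b_0^{0.017}\frac{a_n}{\la n\ra},\qquad\|d\Psi^{-1}\|\leq T^{6\cdot10^4},
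\end{equation}
\begin{equation}\label{eq:final}
H\circ\Psi=Z_2+Z_J+P_J+\mathcal R,\qquad|\{z_n,\mathcal R\}|\leq a_n/L .
\end{equation}
For the last bound we used that $2^{-K}$ is smaller than any fixed power of $1/L$, since $K$ is of order $(\log T)^2$.

\medskip
\noindent\underline{\emph{$\triangleright$ The set of good data.}} The law $\mathbb Q$ of $(z_n(0))_{|n|\leq L}$ has a density proportional to $\exp(-\sum|z_n|^2/\rho_n^2)$. The map $\phi_j$ preserves the Lebesgue measure. By Theorem \ref{thm:NF}(b), it changes the exponent by at most
$$
\sum_{|n|\leq L}3K^2b_j^{0.017}\la n\ra^{-1}\leq b_j^{0.01}.
$$
Hence $\mathbb Q(\phi_j(A))\geq\exp(-b_j^{0.01})\,\mathbb Q(A)$ for every Borel set $A\subset U_{j+1}$. We apply this successively, starting from $\{v:I(v)\in\mathcal G\}$, and use \eqref{eq:G}. With probability at least $1-\eps^c$, where $c=10^{-12}$, we then have
\begin{itemize}
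\item $(z_n(0))_{|n|\leq L}=\Psi(v(0))$ with $I(v(0))\in\mathcal G$;
\item $b_0^{0.005}\rho_n\la n\ra^{-0.6}\leq|z_n(0)|\leq a_n/2$ for all $n\in\mathbb Z$.
\end{itemize}
Indeed, the lower bounds fail with probability $\lesssim b_0^{0.01}$. We fix such a datum.

\medskip
\noindent\underline{\emph{$\triangleright$ Control of the actions.}} We now return to the full equation \eqref{eq:z}. The space defined by $\sup_{n\in\mathbb Z}|z_n|/a_n<\infty$ is a convolution algebra. So Duhamel's formula gives a local solution, which can be continued while this norm is finite. We argue by continuity, for $|t|\leq T$, under the assumptions that $|z_n(t)|\leq a_n$ for all $n$ and that $(z_n(t))_{|n|\leq L}=\Psi(v(t))$ with $v(t)\in U_J$.

We have $|f(\Phi)_n|\lesssim(K\eps)^2a_n$. Hence, for $|n|>L$,
\begin{equation}\label{eq:tail}
\big||z_n(t)|-|z_n(0)|\big|\leq Ta_n/\la n\ra\leq T^{-1}a_n\la n\ra^{-3/4}.
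\end{equation}
The modes $|n|\leq L$ solve the truncated equation up to a forcing term. Each monomial of this term contains a mode larger than $L$, so its $n$-th component is at most $a_L/\omega_n\lesssim a_n/L$. By \eqref{eq:Psi} and \eqref{eq:final},
$$
\partial_tv_n=\{z_n,Z_2+Z_J+P_J\}(v)+\mathcal O\big(T^{6\cdot10^4}a_n/L\big).
$$
The error is at most $T^{-10}a_n\la n\ra^{-3/4}$, and the integrable part does not change $|v_n|$. Lemma \ref{lem:field} and \eqref{eq:prep} give, for $|t|\leq T\leq1/b_J$,
\begin{equation}\label{eq:drift}
\big||v_n(t)|-|v_n(0)|\big|\leq b_J\,a_n\la n\ra^{-3/4},
\end{equation}
and also $|I_n(v(t))-I_n(v(0))|\leq b_J^3$ if $n$ is open at scale $b_J$. Modes with $a_n^2>\gamma^{(J)}$ are open. So each action of $v$ moves by less than $\beta_{J,n}/2$, and $v(t)$ remains in a compact subset of $U_J$. Together with \eqref{eq:tail}, this closes the continuity argument.

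\medskip
\noindent\underline{\emph{$\triangleright$ Conclusion.}} By \eqref{eq:Psi}, \eqref{eq:tail} and \eqref{eq:drift}, for $|t|\leq T$ and all $n\in\mathbb Z$,
$$
\big||z_n(t)|-|z_n(0)|\big|\leq5b_0^{0.017}a_n\la n\ra^{-3/4}\leq b_0^{0.01}|z_n(0)| .
$$
The second inequality uses $a_n\lesssim K\rho_n\la n\ra^{0.1}$ and the lower bound on $|z_n(0)|$. Since $3b_0^{0.01}\leq\eps^c$ and $c_0\geq c/\sigma^2$, the theorem is proved. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Choose $\vartheta_n(t)$ so that $e^{i\vartheta_n(t)}u_n(0)$ and $u_n(t)$ have the same argument. By Theorem \ref{thm:main},
$$
|u_n(t)-e^{i\vartheta_n(t)}u_n(0)|=\big||u_n(t)|-|u_n(0)|\big|\leq\eps^c|u_n(0)| .
$$
We square, multiply by $\la n\ra^{2s}$ and sum over $n$. \qed

\end{document}
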